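\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\mbox{\rule{1ex}{1.4ex}}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Dc}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\title{{\bf Construction and convergence of marginal deformations of $N=(2,2)$ superconformal field theories}}
\author{Claude}
\date{Autonomous unpublished manuscript}

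\begin{document}
\maketitle

\begin{abstract}
We construct, in genus zero and to all orders, the deformation of a unitary
$N=(2,2)$ superconformal field theory by an arbitrary combination of marginal
chiral and twisted chiral fields. We then prove that the perturbation series
converge if the initial theory satisfies a stability estimate, and we prove this
estimate for lattice theories. The radius of convergence depends on an upper
bound for the weights of the fields, but not on their number or their positions.
In particular, we obtain convergent correlation functions for an $80$-parameter
family through the Gepner model $(1)^{6}$ of K3 type. This family is not obtained
from products of Heisenberg currents, and its conformal weights take irrational values.
\end{abstract}

\section{Introduction}

Two-dimensional conformal field theories are expected to occur in continuous
families. The most prominent examples are the $N=(2,2)$ superconformal field
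theories associated to Calabi--Yau manifolds. The construction of these theories,
and the study of their moduli space, are among the open problems listed by Huang
in \cite{H2}. The theory of vertex operator algebras is by now very effective for
rational theories; see \cite{R} and \cite{Mc} for two recent general results. But
a generic member of a Calabi--Yau family is not expected to be rational, and its
holomorphic fields form only a small part of it.

In this paper we consider only genus zero and the Neveu--Schwarz sector. The
algebraic structure formed by all the fields, holomorphic or not, is then a full
field algebra in the sense of Huang and Kong \cite{HK}.

The known constructions of unitary full field algebras with discrete spectrum are
mostly of three types. The first uses free fields and lattices (see \cite{KO}).
The second uses finitely many modules and intertwining operators for rational
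vertex operator algebras (see \cite{HK}, and \cite{H1} for constructions of the
underlying vertex algebras). The third deforms a given theory by products of
holomorphic and antiholomorphic Heisenberg currents (see \cite{Mo}, and
\cite{BFM} for a convergent expansion in a model of this kind). Physicists reach
the generic Calabi--Yau theory in a different way. They start from a Gepner model
\cite{G} and perturb it by marginal fields. Dixon \cite{D} argued that
supersymmetry keeps the perturbed theory conformal at every order. To our
knowledge, neither the existence of such a deformation to all orders nor the
convergence of the resulting series has been proved outside the third type.

We first construct these deformations to all orders (Theorem \ref{formal}).
Every marginal chiral or twisted chiral field of a unitary $N=(2,2)$ theory, and
every linear combination of such fields, is tangent to a formal family of
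$N=(2,2)$ theories. This is an analogue of the Bogomolov--Tian--Todorov theorem.

We then prove our main result, the convergence of the construction (Theorem
\ref{main}). Assume that the initial theory is stable, which means that
multiplying $n$ states in disjoint discs costs at most a factor $C^{n}$. Given
$E\ge 2$, there is one ball of coupling constants on which all the correlation
functions of fields of weight at most $E$ converge, for any number of fields and
at all distinct points. The sums satisfy the superconformal Ward identities and
the operator product expansion through weight $E$. Lattice theories are stable.
So the result applies to the Landau--Ginzburg models with Fermat cubic potentials
and to the Gepner models $(1)^{6}$ and $(1)^{9}$.

Our lower bound for the radius depends on $E$. We therefore do not prove that the
whole operator product expansion converges at a fixed nonzero coupling, nor do we
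prove reflection positivity there. We also do not treat higher genus, and we do
not compare our theories with geometric sigma models.

The first-order formula that we use is a connection of the type introduced by
Ranganathan, Sonoda and Zwiebach \cite{RSZ}. The idea of iterating such a formula
as a differential equation appears in \cite{HH}, \cite{Ho} and \cite{B}. Our
induction over truncated polynomial rings is modeled on the $T^{1}$-lifting
method of Ran and Kawamata \cite{K}. The convergence proof never writes down an
$n$-fold integral. It applies Cauchy's method of majorants to a class of diagrams
of discs and annuli that is closed under differentiation in the coupling. These
diagrams are suggested by the vertices and propagators of closed string field
theory \cite{Z}.

The paper is organized as follows. Section 2 gives the definitions and proves
that lattice theories are stable. Section 3 contains the formal construction.
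Section 4 contains the proof of convergence and the examples.

\section{Superconformal full field algebras}

In this section we adapt the definition in \cite{HK} to coefficients in a
truncated polynomial ring. We then introduce marginal fields and stability.

Fix $\delta>0$ such that $1/\delta$ is an even integer. Let
$F=\coprod F_{h,\bar h}$ be a vector space graded by $h,\bar h\in\delta\N$ with
$h-\bar h\in\frac12\Z$. A vector in $F_{h,\bar h}$ has {\it bidegree}
$(h,\bar h)$, {\it weight} $h+\bar h$ and {\it spin} $h-\bar h$. It is even if
its spin is an integer and odd otherwise. We assume that the weight spaces are
finite dimensional, that $F_{0,0}=\C\one$, and that $F$ has an inner product for
which the bigrading is orthogonal. Let $D_{0}$ and $S$ be the weight and spin
operators, and let $P_{\Delta}$ be the projection onto weight $\Delta$. We write
$\Dc(z,r)$ for the open disc with center $z$ and radius $r$.

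Let $A=\C[t]/(t^{k+1})$ and $F_{A}=F\otimes A$. The norm of an element of $F_{A}$
is the sum of the norms of its coefficients. Let $\overline{F}_{A}$ be the
product of the weight spaces of $F_{A}$. The words bidegree and weight always
refer to the fixed grading of $F$.

\begin{defn}\label{ffa}
{\rm A {\it full field algebra over $A$} consists of even $A$-multilinear maps
$$(\psi_{1},\dots,\psi_{n})\mapsto m(\psi_{1},z_{1};\dots;\psi_{n},z_{n})\in\overline{F}_{A},\qquad n\ge 0,$$
whose components depend continuously on distinct $z_{1},\dots,z_{n}\in\C$, and an
$A$-linear operator $D=D_{0}+\cN$, where $\cN$ preserves the bigrading and is
divisible by $t$. They satisfy the following axioms.
\begin{enumerate}
\item {\it Symmetry and unit}: $m$ is symmetric in the pairs $(\psi_{i},z_{i})$,
with the usual signs. Its value for $n=0$ is $\one$, and $m(\psi,0)=\psi$.
\item {\it Covariance}: For $u>0$, $\vartheta\in\R$ and $g=u^{D}e^{i\vartheta S}$,
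$$g\,m(\psi_{1},z_{1};\dots;\psi_{n},z_{n})
=m(g\psi_{1},ue^{i\vartheta}z_{1};\dots;g\psi_{n},ue^{i\vartheta}z_{n}).$$
\item {\it Bounds}: If the closures of the discs $\Dc(z_{i},r_{i})$ are disjoint
and lie in $\Dc(0,R)$, and $\psi_{i}$ has weight $\Delta_{i}$, then
$$\|P_{\Delta}m(\psi_{1},z_{1};\dots;\psi_{n},z_{n})\|\le CR^{\Delta}\prod_{i}r_{i}^{-\Delta_{i}}\|\psi_{i}\|,$$
where $C$ is a locally bounded function of the $z_{i}$, the $r_{i}$ and $R$.
Also $\|\cN P_{\Delta}\|\le C_{\eta}e^{\eta\Delta}$ for every $\eta>0$.
\item {\it Associativity}: If $l\ge0$ and $|y_{j}|<|z_{i}-z|$ for all $i,j$, then
\begin{multline*}
m(\psi_{1},z_{1};\dots;\psi_{n},z_{n};\chi_{1},z+y_{1};\dots;\chi_{l},z+y_{l})\\
=\sum_{\Delta}m(\psi_{1},z_{1};\dots;\psi_{n},z_{n};P_{\Delta}m(\chi_{1},y_{1};\dots;\chi_{l},y_{l}),z).
\end{multline*}
\end{enumerate}
A {\it full field algebra over $\C[[t]]$} is a compatible system of such structures for all $k$.}
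\end{defn}

By Axiom 3, the sum in Axiom 4 converges absolutely. More generally, an argument
of $m$ may be any element of $\overline{F}_{A}$ whose components are
$O(r^{\Delta})$, provided that $r$ is smaller than the radius of its disc. We use
this extension freely. We write $\psi(x)$ for the operator
$\chi\mapsto m(\psi,x;\chi,0)$. The {\it correlation functions} are the
components $P_{0}m$.

By continuity and covariance, $m(\cdot,z)$ does not lower weights. By
associativity, it then gives a continuous representation of the group $\C$ on each
quotient of $F_{A}$ by the vectors of large weight. Hence
$m(\psi,z)=e^{z\partial+\bar z\bar\partial}\psi$ for operators $\partial$ and
$\bar\partial$ of bidegrees $(1,0)$ and $(0,1)$. Applying associativity with $l=1$,
we see that $m$ is real analytic, and that differentiation in $z_{i}$ or
$\bar z_{i}$ amounts to applying $\partial$ or $\bar\partial$ to $\psi_{i}$.

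A vector $W$ of bidegree $(h,0)$ is {\it holomorphic} if $\bar\partial W=0$. In
this case $W(z)=\sum_{j\in\Z}W_{(j)}z^{-j-1}$, where $W_{(j)}$ has bidegree
$(h-j-1,0)$. Associativity gives the Laurent expansions of $m(W,z;\cdots)$ at the
other points and at infinity. The residue theorem then gives the usual commutator
formula for the modes, and for $j\ge0$ the {\it Ward identity}
\begin{equation}\label{ward}
W_{(j)}m(\psi_{1},z_{1};\dots;\psi_{n},z_{n})
=\sum_{i=1}^{n}\sum_{l=0}^{j}\pm\binom{j}{l}z_{i}^{j-l}m(\dots;W_{(l)}\psi_{i},z_{i};\dots).
\end{equation}
Antiholomorphic vectors are defined in the same way. Their modes supercommute with
those of holomorphic vectors.

\begin{defn}
{\rm A full field algebra is {\it superconformal} if it has holomorphic vectors
$T,J,G^{+},G^{-}\in F$ of weights $2,1,\frac32,\frac32$ whose products
$W_{(j)}W'$, $j\ge0$, are those of an $N=2$ vertex superalgebra, has
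antiholomorphic vectors $\bar T,\bar J,\bar G^{+},\bar G^{-}$ with the same
property, and
\begin{equation}\label{dl}
L(0)+\bar L(0)=D,\qquad L(0)-\bar L(0)=S.
\end{equation}
Here $L(n)=T_{(n+1)}$, $J(n)=J_{(n)}$ and $G^{\pm}_{r}=G^{\pm}_{(r+1/2)}$. Over
$\C$, it is {\it unitary} if $L(n)^{*}=L(-n)$, $J(n)^{*}=J(-n)$ and
$(G^{+}_{r})^{*}=G^{-}_{-r}$, and similarly for the barred modes.}
\end{defn}

Comparing (\ref{ward}) for $L(0)$ and $\bar L(0)$ with covariance gives
$\partial=L(-1)$ and $\bar\partial=\bar L(-1)$. Our normalization is
$[J(n),G^{\pm}_{r}]=\pm G^{\pm}_{n+r}$ and
$$\{G^{+}_{r},G^{-}_{s}\}=2L(r+s)+(r-s)J(r+s)+\frac{c}{3}\Big(r^{2}-\frac14\Big)\delta_{r+s,0}.$$

Let $F$ be unitary, and let $q,\bar q$ denote eigenvalues of $J(0),\bar J(0)$. The
relation above gives $h\ge|q|/2$ and $\bar h\ge|\bar q|/2$. For signs
$\sigma,\tau$, let $F^{\sigma\tau}$ be the span of the vectors with $h=\sigma q/2$
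and $\bar h=\tau\bar q/2$. These are the four spaces of chiral primary fields of
\cite{LVW}. The same relation shows that the operators
\begin{equation}\label{four}
G^{\sigma}_{-1/2},\qquad G^{-\sigma}_{1/2},\qquad \bar G^{\tau}_{-1/2},\qquad \bar G^{-\tau}_{1/2}
\end{equation}
vanish on $F^{\sigma\tau}$. We define the space of {\it marginal fields} to be
$$\cM=\bigoplus_{\sigma,\tau}\big(F^{\sigma\tau}\cap F_{1/2,1/2}\big).$$
For $\varphi=\sum\varphi^{\sigma\tau}\in\cM$, we put
\begin{equation}\label{O}
\cO_{\varphi}=\sum_{\sigma,\tau}G^{-\sigma}_{-1/2}\bar G^{-\tau}_{-1/2}\varphi^{\sigma\tau}.
\end{equation}

\begin{defn}
{\rm A full field algebra over $\C$ is {\it stable} if for each $0<\theta<1$ there
is $C_{\theta}$ such that
$$\big\|\theta^{D}m\big((\theta r_{1})^{D}\psi_{1},z_{1};\dots;(\theta r_{n})^{D}\psi_{n},z_{n}\big)\big\|
\le C_{\theta}^{n+1}\prod_{i}\|\psi_{i}\|$$
for all $n$, all $\psi_{i}\in F$ and all disjoint discs $\Dc(z_{i},r_{i})\subset\Dc(0,1)$.}
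\end{defn}

This estimate implies Axiom 3. Its additional content is that the constant does
not depend on the configuration and grows only exponentially with $n$.

Let $\Lambda\subset\R^{p}\oplus\R^{p'}$ be a lattice on which
$\alpha_{L}\cdot\beta_{L}-\alpha_{R}\cdot\beta_{R}$ takes integer values, with
$|\alpha_{L}|^{2},|\alpha_{R}|^{2}\in2\delta\Z$ for $\alpha\in\Lambda$. Let
$F_{\Lambda}$ be the sum over $\alpha\in\Lambda$ of the Fock spaces of charge
$\alpha$ for $p$ holomorphic and $p'$ antiholomorphic free bosons. The products of
the usual vertex operators are given by Wick's formula and satisfy Axioms 1, 2
and 4 (see \cite{KO} and \cite{Mo}).

\begin{prop}\label{lattice}
The full field algebra $F_{\Lambda}$ is stable.
\end{prop}
\pf
We use Onsager's electrostatic argument \cite{O}. Up to a sign, Wick's formula is
a product over the $p+p'$ bosons. Consider one holomorphic boson, with modes
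$\beta(j)$. The antiholomorphic case is the complex conjugate. For real $\alpha$
and a finite sequence $\xi=(\xi_{j})$, let
$$e(\alpha,\xi)=\exp\Big(\sum_{j\ge1}\xi_{j}\beta(-j)/j\Big)e^{\alpha},\qquad
\|e(\alpha,\xi)\|^{2}=\exp\Big(\sum_{j}|\xi_{j}|^{2}/j\Big).$$
Take such vectors $e_{0},\dots,e_{n}$ with $\alpha_{0}=\alpha_{1}+\dots+\alpha_{n}$.
For $i\ge1$, let $\mu_{i}$ be the real measure
$$\Big(\alpha_{i}+2\,{\rm Re}\sum_{j}\xi_{ij}e^{-\sqrt{-1}\,j\vartheta}\Big)\frac{d\vartheta}{2\pi}$$
on the boundary of $\Dc(z_{i},r_{i})$. Let $\mu_{0}$ be the negative of the
corresponding measure on the unit circle, and put $r_{0}=1$. Write
$\langle\mu,\mu'\rangle=\iint\log|z-y|\,d\mu(z)\,d\mu'(y)$. Wick's formula gives
$$\big|\big(e_{0},m(r_{1}^{D}e_{1},z_{1};\dots;r_{n}^{D}e_{n},z_{n})\big)\big|
=\prod_{i}r_{i}^{\alpha_{i}^{2}/2}\exp\sum_{0\le i<l\le n}\langle\mu_{i},\mu_{l}\rangle.$$
The measure $\mu=\sum\mu_{i}$ has total mass zero, so $\langle\mu,\mu\rangle\le0$. Also
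$$\langle\mu_{i},\mu_{i}\rangle=\alpha_{i}^{2}\log r_{i}-\sum_{j}|\xi_{ij}|^{2}/j.$$
So the matrix element is at most $\prod_{i=0}^{n}\|e_{i}\|$.

The normalized monomials in the creation operators form an orthonormal basis of
$F_{\Lambda}$. If $\beta(-j)$ occurs $l$ times in a monomial, we extract it by
Cauchy's formula on the circle $|\xi_{j}|^{2}=jl$. Together with its share of
$\|e(\alpha,\xi)\|$, this costs $\sqrt{l!}\,(e/l)^{l/2}\le(e^{2}l)^{1/4}$. A
monomial of weight $\Delta$ contains $O(\sqrt{\Delta})$ distinct creation
operators. Thus a matrix element between basis vectors of weights
$\Delta_{0},\dots,\Delta_{n}$ is at most $\prod\kappa(\Delta_{i})$, where
$\log\kappa(\Delta)=o(\Delta)$. The dimensions of the weight spaces also grow
subexponentially. By the Cauchy--Schwarz inequality, we can take
$C_{\theta}^{2}=\sum_{\Delta}\kappa(\Delta)^{2}\theta^{2\Delta}\dim P_{\Delta}F_{\Lambda}$.
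\epfv

\section{The formal construction}

In this section we construct the deformation to all orders. We first describe a
first-order deformation of a theory that is already defined over $A$. We then
show that supersymmetry allows this step to be repeated.

Let $(m,D)$ be a full field algebra over $A$. Let $\cO\in F_{A}$ have bidegree
$(1,1)$ and satisfy $D\cO=2\cO$. The variation of $m$ should be the integral over
$x\in\C$ of $m(\cO,x;\cdots)$. This integral diverges at the other points and at
infinity. We remove discs around these points and replace each removed part by a
finite part, which is an operator on the state at that point.

With respect to the weight decomposition, define block matrices
$$I(\rho)=\rho\int_{0}^{2\pi}\cO(\rho e^{i\vartheta})\,d\vartheta,\qquad
I_{0}=\sum_{\Delta}P_{\Delta}I(1)P_{\Delta}.$$
They commute with $S$, and covariance gives $I(\rho)=\rho^{-1}\rho^{D}I(1)\rho^{-D}$.
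Define an antiderivative $K(\rho)$ of $I(\rho)$ by
\begin{equation}\label{K}
P_{\Delta'}K(\rho)P_{\Delta}=\int_{s_{0}}^{\rho}P_{\Delta'}I(s)P_{\Delta}\,ds,\qquad
s_{0}=\begin{cases}0,&\Delta'>\Delta,\\ 1,&\Delta'=\Delta,\\ \infty,&\Delta'<\Delta.\end{cases}
\end{equation}
The integrals converge because $s^{\cN}$ is a polynomial in $\log s$. Distinct
weights differ by at least $\delta$. So Axiom 3 gives, for every $\eta>0$ and
locally uniformly in $\rho$,
\begin{equation}\label{Kbound}
\|P_{\Delta'}K(\rho)P_{\Delta}\|\le C_{\eta}e^{\eta(\Delta+\Delta')}\rho^{\Delta'-\Delta}.
\end{equation}
A change of variable gives
\begin{equation}\label{Kscale}
u^{D}K(\rho)u^{-D}=K(u\rho)-\gamma(u),\qquad \gamma(u)=\int_{1}^{u}s^{D}I_{0}s^{-D}\,\frac{ds}{s}.
\end{equation}
In particular, $[D,K(1)]=I(1)-I_{0}$.

Choose discs $\Dc(z_{i},\rho_{i})$ with disjoint closures in $\Dc(0,R)$. Let
$\Omega$ be the complement of these closures in $\Dc(0,R)$. We define
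$\dot D=-I_{0}$ and
\begin{multline}\label{mdot}
\dot m(\psi_{1},z_{1};\dots;\psi_{n},z_{n})=\int_{\Omega}m(\cO,x;\psi_{1},z_{1};\dots;\psi_{n},z_{n})\,d^{2}x\\
+\sum_{i}m(\dots;K(\rho_{i})\psi_{i},z_{i};\dots)-K(R)\,m(\psi_{1},z_{1};\dots;\psi_{n},z_{n}).
\end{multline}

\begin{prop}\label{first}
The expression (\ref{mdot}) converges and is independent of the radii. The pair
$(m+\epsilon\dot m,D+\epsilon\dot D)$ satisfies the axioms of Definition
\ref{ffa} modulo $\epsilon^{2}$.
\end{prop}
\pf
Let radii $r_{i}$ and $R_{0}$ be as in Axiom 3. In (\ref{mdot}), take $\rho_{i}$
slightly larger than $r_{i}$ and $R$ slightly smaller than $R_{0}$. The integral
satisfies the required bound because the closure of $\Omega$ is compact. The
$i$-th term satisfies it by (\ref{Kbound}) and Axiom 3 for a disc slightly larger
than $\Dc(z_{i},\rho_{i})$. The last term satisfies it by (\ref{Kbound}) and Axiom
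3 for an outer radius slightly smaller than $R$. The convergence is locally
uniform, so $\dot m$ is continuous. The bound for $I_{0}$ follows from Axiom 3.

By associativity, integration over an annulus around $z_{i}$ inserts
$\int I(s)\,ds$ in front of $\psi_{i}$. Integration over an annulus around all the
points applies $\int I(s)\,ds$ to $m$. Since $K'=I$, the expression does not depend
on the radii. For the same reason, $\dot m(\psi,0)=0$. For $n=0$ we get $\dot m=0$,
because $\cO(x)\one$ has no component of weight zero. Symmetry and covariance under
rotations are clear.

Apply $u^{D}$ to (\ref{mdot}) and rescale $x$ and all the radii by $u$. By
(\ref{Kscale}),
$$u^{D}\dot m(\dots;\psi_{i},z_{i};\dots)=\dot m(\dots;u^{D}\psi_{i},uz_{i};\dots)
-\sum_{i}m(\dots;\gamma(u)u^{D}\psi_{i},uz_{i};\dots)+\gamma(u)u^{D}m,$$
where every argument in the middle terms is rescaled. The variation of $u^{D}$ in
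the direction $\dot D$ is $-\gamma(u)u^{D}$. So this is the variation of Axiom 2.

For Axiom 4, choose $\rho$ with $|y_{j}|<\rho<|z_{i}-z|$, and take the discs around
the points small. Split the integral for the left-hand side along $|x-z|=\rho$.
Apply associativity for $m$, counting $x$ among the points $z+y_{j}$ on the inner
part and among the points $z_{i}$ on the outer part. Apply it also to the terms
containing $K$. Then add and subtract the term with $K(\rho)$ inserted between the
two factors. The result is the variation of the right-hand side, where the outer
factor is computed with radius $\rho$ at $z$, and the inner factor with outer
radius $\rho$.
\epfv

Next we determine when a holomorphic field survives the deformation. If $W$ is
holomorphic and $\psi$ has bidegree $(h,1)$, then
$\psi(x)W=\pm e^{x\partial+\bar x\bar\partial}W(-x)\psi$. Therefore
\begin{equation}\label{right}
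\mbox{every component of $\psi(x)W$ has $\bar h\ge1$.}
\end{equation}
In particular, every component of $K(\rho)W$ has $\bar h\ge1$.

\begin{lemma}\label{current}
Let $W$ be holomorphic. Suppose that, for some $B\in F_{A}$,
\begin{equation}\label{B}
W_{(0)}\cO=\partial B,\qquad W_{(1)}\cO=B,\qquad W_{(j)}\cO=0\quad(j\ge2).
\end{equation}
Then $\dot m(W,z;\cdots)$ is holomorphic in $z$. For $j\ge0$, the variation of $W_{(j)}$ is
\begin{equation}\label{mode}
\dot W_{(j)}=[W_{(j)},K(1)]-\frac{i}{2}\oint_{|x|=1}x^{j}B(x)\,d\bar x.
\end{equation}
For antiholomorphic $W$, the same holds with $\bar\partial$ in (\ref{B}) and with
last term $+\frac{i}{2}\oint\bar x^{j}B(x)\,dx$.
\end{lemma}
\pf
By (\ref{B}),
$$m(W,z;\cO,x;\cdots)=\frac{\partial}{\partial x}\frac{m(B,x;\cdots)}{z-x}+H(z,x),$$
where $H$ is holomorphic in $z$ also at $z=x$. In (\ref{mdot}), let the radius
$\rho$ at $z$ tend to zero. The operator $K(\rho)$ preserves spin. So by
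(\ref{right}), every component of $K(\rho)W$ has larger weight than $W$, and its
contribution tends to zero. The first term above is integrated by Stokes' theorem.
The boundary integral over $|x-z|=\rho$ tends to zero, since there
$d\bar x/(x-z)=-ie^{-2i\vartheta}d\vartheta$. Let $\Omega_{0}$ be the region
obtained by removing only the discs at the other points. We obtain
$$\dot m(W,z;\cdots)=\int_{\Omega_{0}}H(z,x)\,d^{2}x
+\frac{i}{2}\oint_{\partial\Omega_{0}}\frac{m(B,x;\cdots)}{z-x}\,d\bar x+\cdots,$$
where the omitted terms contain $K$ at the other points and at infinity. Every
term is holomorphic for $z\in\Omega_{0}$.

Now take one other vector $\psi$, placed at $0$, and
$\Omega_{0}=\{\rho<|x|<R\}$ with $\rho<1<R$. Multiply by $z^{j}/2\pi i$ and
integrate over $|z|=1$. In the term $H$, the contour can be shrunk to a small
circle around $0$, which gives $\cO(x)W_{(j)}\psi$. The result is
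$$(K(R)-K(\rho))W_{(j)}\psi-\frac{i}{2}\oint_{|x|=\rho}x^{j}B(x)\psi\,d\bar x
+W_{(j)}K(\rho)\psi-K(R)W_{(j)}\psi.$$
Letting $\rho\to1$ in each block gives (\ref{mode}). The antiholomorphic case is
proved in the same way.
\epfv

We can now give the formal construction.

\begin{thm}\label{formal}
Let $F$ be a unitary superconformal full field algebra over $\C$ and let
$\varphi\in\cM$. There is a unique superconformal full field algebra over
$\C[[t]]$, with the same eight vectors $T,\dots,\bar G^{-}$ and with the given value
at $t=0$, that has the following property. The vector $\cO=\cO_{\varphi}$, computed
by (\ref{O}) with the deformed modes, satisfies $D\cO=2\cO$, and
\begin{equation}\label{ode}
\frac{dm}{dt}=\dot m,\qquad \frac{dD}{dt}=\dot D.
\end{equation}
The central charges, $J(0)$ and $\bar J(0)$ are independent of $t$, and the
operators (\ref{four}) vanish on $F^{\sigma\tau}$ to all orders. The coefficients of
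$t^{k}$ in $m$ and $D$ are homogeneous polynomials of degree $k$ in $\varphi$.
\end{thm}
\pf
Suppose that the structure has been constructed over $A=\C[t]/(t^{k+1})$ with all
the stated properties, and with (\ref{ode}) valid modulo $t^{k}$.

We first check the hypotheses of Lemma \ref{current}. The operators (\ref{four})
kill $\varphi^{\sigma\tau}$. The anticommutation relations then show that
$L(0)$ and $\bar L(0)$ act on it by $\frac12$. The operators $G^{\sigma}_{1/2}$,
$L(1)$ and $J(1)$ also kill it, since $F$ has no vectors with $h<|q|/2$. Put
$\chi=\bar G^{-\tau}_{-1/2}\varphi^{\sigma\tau}$ and $\cO'=G^{-\sigma}_{-1/2}\chi$.
The commutation relations give
$$G^{\sigma}_{-1/2}\cO'=2\partial\chi,\qquad G^{\sigma}_{1/2}\cO'=2\chi,\qquad L(0)\cO'=\cO',$$
and they show that $G^{-\sigma}_{\pm1/2}$, $J(0)$, $J(1)$ and $L(1)$ kill $\cO'$.
Higher modes kill $\cO'$ because $h\ge0$. Hence (\ref{B}) holds with
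\begin{equation}\label{Bs}
B=\cO\ \mbox{ for }T,\qquad B=0\ \mbox{ for }J,\qquad
B=2\sum_{\tau}\bar G^{-\tau}_{-1/2}\varphi^{\sigma\tau}\ \mbox{ for }G^{\sigma}.
\end{equation}
The barred fields are treated symmetrically. In particular, $D\cO=2\cO$.

Extend $m$ and $D$ to $\C[t]/(t^{k+2})$ by integrating $\dot m$ and $\dot D$ from
$t=0$. This is the only extension compatible with (\ref{ode}). Each identity in
Definition \ref{ffa} holds at $t=0$, and its derivative holds modulo $t^{k+1}$ by
Proposition \ref{first}. That proposition also gives the bounds. So the extension
is a full field algebra. By Lemma \ref{current}, the eight vectors remain
holomorphic or antiholomorphic, and the derivatives of their modes are given by
(\ref{mode}).

Let $W,W'$ be among $T,J,G^{\pm}$, and let $j\ge0$. The vector $\dot W_{(j)}W'$ has
$\bar h=0$, since $W$ remains holomorphic. But by (\ref{right}), each term in
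(\ref{mode}) applied to $W'$ has only components with $\bar h\ge1$. So the products
$W_{(j)}W'$ do not vary. The same is true for the barred fields. Next,
(\ref{mode}) and (\ref{Bs}) give
$$\dot J(0)=[J(0),K(1)]=0,\qquad \dot L(0)=[L(0),K(1)]-\tfrac12I(1),$$
and the same formulas for the barred modes. Since $[D,K(1)]=I(1)-I_{0}$ and
$[S,K(1)]=0$, the equations (\ref{dl}) are preserved. The extension is therefore
superconformal.

It remains to treat (\ref{four}). Let $\Pi$ be the projection onto
$F^{\sigma\tau}$. The operators (\ref{four}) preserve $h-\sigma q/2$ and
$\bar h-\tau\bar q/2$, so they commute with $\Pi$, also in the extension. Over $A$,
each of them satisfies $X\Pi=\Pi X=0$. Let $X$ be one of the first two. Then
$\Pi[X,K(1)]\Pi=0$. By (\ref{mode}), it is enough to prove $\Pi B(x)\Pi=0$. By
(\ref{Bs}), $B$ is a sum of vectors $\bar G^{\tau'}_{-1/2}\psi$ with $\psi$ even and
$\bar G^{\tau'}_{1/2}\psi=0$. The Ward identity gives two expressions for such a
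field:
$$(\bar G^{\tau'}_{-1/2}\psi)(x)=[\bar G^{\tau'}_{-1/2},\psi(x)]=\bar x^{-1}[\bar G^{\tau'}_{1/2},\psi(x)].$$
If $\tau'=\tau$, the first is a commutator with an operator in (\ref{four}). If
$\tau'=-\tau$, the second is. In both cases $\Pi B(x)\Pi=0$. The last two operators
in (\ref{four}) are treated symmetrically. This completes the induction.

The last assertion follows by induction from (\ref{ode}), since $\cO_{\varphi}$ is
linear in $\varphi$.
\epfv

\begin{rema}
{\rm The correlation functions of the deformation are M\"obius covariant. By
(\ref{ward}), it is enough to show that $L(1)F_{1,0}=\bar L(1)F_{0,1}=0$ to all
orders. This holds at $t=0$ by unitarity. Suppose that it holds over $A$, and let
$v\in F_{1,0}$. The function $f(x)=P_{0}\cO(x)v$ is $x^{-2}\bar x^{-1}$ times a
polynomial in $\log|x|$. The Ward identity for $\bar L(1)$ gives
$(\bar x\partial_{\bar x}+2)f=0$, so $f=0$. Since $K(1)$ has zero diagonal blocks,
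(\ref{mode}) now gives $\dot L(1)v=0$. The other case is symmetric.}
\end{rema}

\section{Convergence}

In this section $F$ is a stable unitary superconformal full field algebra over
$\C$, and $(m,D)$ is its deformation from Theorem \ref{formal}. Fix
$E\in\delta\N$ with $E\ge2$. Let $\cF$ be the finite-dimensional space of vectors
of weight at most $E$. Let $P$ be the projection onto $\cF$, and put $Q=1-P$. The
projections $P$ and $Q$ do not depend on $t$, and they commute with $D$.

Equation (\ref{ode}) expresses the derivative of an $n$-point function through an
integral of $(n+1)$-point functions. To control this integral near a collision, we
must also estimate remainders of operator product expansions. Their derivatives
involve nested remainders. The following diagrams describe all of these at once.

\begin{defn}
{\rm A {\it diagram} $\Gamma$ consists of a disc $\Dc(z_{0},R)$, called the
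{\it root}, a nonempty finite set of discs $\Dc(z_{i},r_{i})$, called
{\it leaves}, and a finite set of annuli $a<|z-c|<b$ with $b/a\ge\frac43$, called
{\it necks}. The leaves and necks are mutually disjoint and lie in the root, and
each neck encloses at least one leaf. The diagram is {\it reduced} if $b/a\ge8$
for every neck.}
\end{defn}

The {\it children} of the root or of a neck are the leaves and necks immediately
inside it. Given a vector $\psi_{i}\in\cF$ for each leaf, we assign states from
the inside out. The state of a leaf is $r_{i}^{D}\psi_{i}$. For a neck, we apply
$m$ to the states of its children, placed at their centers relative to the center
of the neck, and then apply $Q$. For the root we do the same, with $R^{-D}P$ in
place of $Q$. All sums converge at each order in $t$ by Axiom 3. The result is the
{\it amplitude} $\cA(\Gamma)$. It is a power series in $t$ whose coefficients are
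multilinear maps on $\cF$ with values in $\cF$. We use the operator norm for such
maps.

Let $\nu(\Gamma)$ be the total number of leaves and necks, and put
$$g(\Gamma)=\prod_{\rm necks}\Big(\frac ab\Big)^{E+\delta},\qquad
d(y)=\min_{\rm leaves}(|y-z_{i}|+r_{i}),\qquad
w(\Gamma)=\int_{\Dc(z_{0},2R)}\frac{d^{2}y}{d(y)^{2}}.$$
The number $w(\Gamma)$ measures the room available for one more field. The point
of the next lemma is that inserting such a field changes $w$ only by a bounded
amount.

\begin{lemma}\label{size}
Let $s\ge1$. The constants $C$ below are absolute.
\begin{enumerate}
\item We have $1\le\nu(\Gamma)\le Cw(\Gamma)$.
\item Each of the following operations increases $w$ by at most $8\pi\log s$:
dividing the radius of a leaf by $s$; adding a leaf $\Dc(x,r)$ with $d(x)\le sr$;
multiplying $R$ by $s$. The leaves need not be disjoint for this.
\item Suppose that an annulus $a<|z-c|<b$ in the root, with $b/a\ge\frac43$, meets
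no leaf and encloses at least one. Let $w_{\rm in}$ be computed from the enclosed
leaves and the root $\Dc(c,a)$. Let $w_{\rm out}$ be computed from the other
leaves, the new leaf $\Dc(c,b)$ and the original root. Then
$w_{\rm in}+w_{\rm out}\le w(\Gamma)+C$.
\end{enumerate}
\end{lemma}
\pf
On a leaf, $d\le2r_{i}$. On a neck, $d(y)\le|y-c|+a\le2|y-c|$. So each leaf and
each neck contributes a fixed positive amount to $w$. This proves Part 1.

The function $d$ is $1$-Lipschitz, and
$$\int_{\C}\big((|y|+r)^{-2}-(|y|+sr)^{-2}\big)\,d^{2}y=2\pi\log s.$$
This proves Part 2 for the first two operations. For the third, note that
$d(y)\ge|y-z_{0}|/2$ when $|y-z_{0}|\ge2R$.

In Part 3, the two new functions satisfy $d_{\rm in}\ge d$ and $d_{\rm out}\ge d$. At
each point, at least one of them is at least $(b-a)/2\ge a/6$. Hence
$d_{\rm in}^{-2}+d_{\rm out}^{-2}\le d^{-2}+36a^{-2}$ on $\Dc(c,2a)$. Integrating
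proves the assertion.
\epfv

For power series $f=\sum f_{k}t^{k}$ and $p=\sum p_{k}t^{k}$, we write $f\ll p$ if
$\|f_{k}\|\le p_{k}$ for every $k$. The main estimate is the following.

\begin{prop}\label{estimate}
There are a constant $C_{0}\ge1$ and a convergent power series $U(t)$, with
nonnegative coefficients and $U(0)=0$, such that
\begin{equation}\label{maj}
\cN P\ll U,\qquad \cA(\Gamma)\ll C_{0}^{\nu(\Gamma)}g(\Gamma)\,e^{w(\Gamma)U}
\end{equation}
for every reduced diagram $\Gamma$ and every $\varphi\in\cM$ with $\|\varphi\|\le1$.
\end{prop}
\pf
At $t=0$, apply stability with $\theta=\frac12$ to each occurrence of $m$ in
$\cA(\Gamma)$. For a child that is a neck, we use the disc $\Dc(c,b)$. For the
enclosing disc, we use the inner disc of the enclosing neck, or the root. The
factors $\theta^{-D}$ cost at most $2^{E}$ at each leaf and at the root. A neck
contributes $(4a/b)^{D}Q$, whose norm is at most $(4a/b)^{E+\delta}$. This gives
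(\ref{maj}) at order zero for a suitable $C_{0}$, which we now fix.

We shall take $U$ to be the solution of
\begin{equation}\label{U}
U'=\frac{C_{1}e^{C_{1}U}}{\delta-C_{1}U},\qquad U(0)=0,
\end{equation}
for a large constant $C_{1}$. This solution is convergent and has nonnegative
coefficients. Assume (\ref{maj}) through order $k$. All the majorizations below are
understood through order $k$. The letter $C$ denotes constants that may depend on
$F$, $E$ and $C_{0}$, but not on $\Gamma$, $\varphi$, $k$ or $C_{1}$.

\medskip
{\it Step 1: consequences of the induction hypothesis.} Since $\cN$ commutes with
$D_{0}$,
\begin{equation}\label{sD}
s^{\cN}P\ll e^{|\log s|U},\qquad s^{D}P\ll\max(1,s^{E})\,e^{|\log s|U}\qquad(s>0).
\end{equation}
The modes in (\ref{O}) and the operator $PI(1)P$ are integrals of amplitudes of
diagrams with two leaves of fixed radii, composed with operators (\ref{sD}) for
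fixed $s$. Using also (\ref{K}), we obtain
\begin{equation}\label{aux}
\cO\ll Ce^{CU},\qquad PI(1)P\ll Ce^{CU},\qquad
PK(\tfrac14)P,\ PK(4)P\ll\frac{Ce^{CU}}{\delta-CU}.
\end{equation}

Next, (\ref{maj}) holds with an extra factor $Ce^{CU}$ for diagrams having at most
$18$ necks with $b/a<8$. To see this, write $Q=1-P$ at such a neck. By
associativity, the term $1$ is the amplitude of the diagram with that neck
deleted. The term $P$ is the composition of
$\cA(\Gamma_{\rm out})$, $(a/b)^{D}$ and $\cA(\Gamma_{\rm in})$. Here
$\Gamma_{\rm in}$ is the part of the diagram inside the neck, with root
$\Dc(c,a)$, and $\Gamma_{\rm out}$ is the rest, with the new leaf $\Dc(c,b)$. In
both terms, the product of the factors $g$ changes by a bounded factor, and the
sum of the numbers $\nu$ does not increase. By Lemma \ref{size}, the sum of the
numbers $w$ increases by at most $C$. We repeat this for each short neck. All the
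diagrams produced in Steps 3 and 4 have at most $18$ short necks.

\medskip
{\it Step 2: the derivative of an amplitude.} Let $\Gamma$ be reduced, with
$z_{0}=0$. Differentiate each occurrence of $m$ by (\ref{mdot}). We use the radius
$r_{i}/4$ at a leaf and the outer radius $4R$ at the root. At a neck, we use the
radius $b/2$ for the outer factor and the outer radius $2a$ for the inner factor.
The two terms containing $K$ at a neck replace $Q$ by
$$K(b/2)Q-QK(2a)=\int_{2a}^{b/2}QI(u)Q\,du+PK(b/2)Q-QK(2a)P.$$
At the leaves and the root we also differentiate $r_{i}^{D}$ and $R^{-D}$. The
derivative of $r^{D}$ is $-\gamma(r)r^{D}$, and these terms combine with $K$ by
(\ref{Kscale}). Using (\ref{K}), we find that $d\cA(\Gamma)/dt$ is the sum of the
following terms.
\begin{enumerate}
\item[(a)] The integral, over
$\Omega=\Dc(0,4R)\setminus\bigcup\Dc(z_{i},r_{i}/4)$, of the amplitude with $\cO$
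inserted at $x$. For a given neck, $x$ counts as inside if $|x-c|<2a$ and as
outside if $|x-c|>b/2$. In between, $Q$ is inserted on both sides of $\cO(x)$.
\item[(b)] For each leaf $\Dc(c,r)$, the amplitude with its state $r^{D}\psi$ replaced by
$$r^{D}PK(\tfrac14)\psi+\int_{0}^{r/4}QI(u)r^{D}\psi\,du.$$
\item[(c)] The amplitude with $R^{-D}P$ replaced by
$$-PK(4)PR^{-D}+\int_{4R}^{\infty}R^{-D}PI(u)Q\,du.$$
\item[(d)] For each neck, the amplitude with its $Q$ replaced by
$$-\int_{b/2}^{\infty}PI(u)Q\,du-\int_{0}^{2a}QI(u)P\,du.$$
\end{enumerate}
Write $M=C_{0}^{\nu(\Gamma)}g(\Gamma)e^{w(\Gamma)U}$ for the majorant of $\cA(\Gamma)$.

\medskip
{\it Step 3: the term (a).} Fix $x\in\Omega$ and put $r=d(x)/16$. We add the leaf
$\Dc(x,r)$ carrying $\cO$. Since $r^{D}\cO=r^{2}\cO$, this produces the factor
$r^{-2}$. To obtain a diagram, we make the following changes. First we replace $R$
by $8R$. This suffices because $d(x)\le5R$.

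If $\Dc(x,r)$ meets the leaf $\Dc(z_{i},r_{i})$, then $16r\le r+2r_{i}$. We replace
$r_{i}$ by $r_{i}/10$. The two discs are then disjoint, since
$|x-z_{i}|\ge r_{i}/4\ge r+r_{i}/10$.

Suppose that $\Dc(x,r)$ meets a neck, and put $u=|x-c|$. Then $16r\le u+a$. If
$u\le2a$, we replace $a$ by $3a$. If $u\ge b/2$, we replace $b$ by $b/4$. Otherwise
we replace the neck by two concentric necks with radii $(a,\frac34u)$ and
$(\frac32u,b)$. In each case the new necks have ratio at least $\frac43$ and avoid
$\Dc(x,r)$. They reproduce the insertions of $Q$ prescribed in (a), and $g$ changes
by a bounded factor.

A leaf that meets $\Dc(x,r)$ has radius at least $r$. A neck that meets it has
$15r\le a+b$, and hence width at least $2r$. So each of them contains a disc of
radius $r$ lying in $\Dc(x,3r)$. These discs are disjoint. Thus at most nine leaves
and necks are changed.

The changes of radii at the leaves and the root are compensated by operators
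(\ref{sD}) with bounded $s$. The numbers $\nu$ and $w$ increase by at most $C$, by
Lemma \ref{size}. By Step 1, the integrand in (a) is majorized by
$Ce^{CU}d(x)^{-2}M$. By Lemma \ref{size} again,
$\int_{\Omega}d(x)^{-2}d^{2}x\le Cw(\Gamma)$. Hence (a) is majorized by
$Cw(\Gamma)e^{CU}M$.

\medskip
{\it Step 4: the terms (b), (c) and (d).} The terms containing $PKP$ are majorized
by $Ce^{CU}M/(\delta-CU)$, by (\ref{aux}). In each of the four remaining integrals,
$\cO$ is inserted at a point $x$ with $|x-c|=u$, where $c=0$ in (c). We give it
the leaf $\Dc(x,u/4)$. The measure then becomes $16\,d\vartheta\,du/u$. We write the
integrands through amplitudes as follows.

In (b), replace the leaf by $\Dc(c,u/2)$, add the leaf at $x$, and add a neck with
radii $(2u,r)$. The vector $\psi$ is replaced by $(2r/u)^{D}\psi$. Put
$\ell=\log(r/4u)$.

In (c), add a neck with radii $(R,u/2)$ and the leaf at $x$, and take the root
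$\Dc(0,2u)$. The output is multiplied by $(2u/R)^{D}$. Put $\ell=\log(u/4R)$.

The first integrand in (d) is a composition of two amplitudes. The inner diagram
consists of the part inside the neck, a neck with radii $(a,u/2)$, the leaf at $x$
and the root $\Dc(c,2u)$. The outer diagram is the rest of $\Gamma$, with the leaf
$\Dc(c,b)$. They are joined by $(2u/b)^{D}$. Put $\ell=\log(2u/b)$.

The second integrand in (d) is also a composition. The inner diagram is the part
inside the neck, with root $\Dc(c,a)$. The outer diagram is the rest of $\Gamma$,
together with a neck with radii $(2u,b)$, the leaf $\Dc(c,u/2)$ and the leaf at
$x$. They are joined by $(2a/u)^{D}$. Put $\ell=\log(2a/u)$.

In all four cases $\ell$ ranges over $[0,\infty)$, and the new neck has ratio at
least $2$. The product of the factors $g$ is at most
$Cg(\Gamma)e^{-(E+\delta)\ell}$. The extra power of $D$ acts on $\cF$, and by
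(\ref{sD}) it is majorized by $Ce^{E\ell}e^{(\ell+C)U}$. The sum of the numbers $\nu$
is at most $\nu(\Gamma)+C$. The sum of the numbers $w$ is at most
$w(\Gamma)+C+C\ell$. For (b) and (c), this follows from Part 2 of Lemma \ref{size}.
For (d), we first apply Part 3 to the annulus with radii $(b/4,b)$ or $(a,2a)$,
respectively, and then apply Part 2. By Step 1, each of the four integrals is
therefore majorized by
$$Ce^{CU}M\int_{0}^{\infty}e^{-\delta\ell}e^{C\ell U}\,d\ell=\frac{Ce^{CU}}{\delta-CU}\,M.$$
This computation is valid coefficient by coefficient because $U(0)=0$.

\medskip
{\it Step 5: conclusion.} There are at most $C\nu(\Gamma)\le Cw(\Gamma)$ terms in
Step 4. We have proved that
$$\frac{d}{dt}\cA(\Gamma)\ll w(\Gamma)\frac{Ce^{CU}}{\delta-CU}\,M,\qquad
\frac{d}{dt}\cN P=-I_{0}P\ll Ce^{CU}$$
through order $k$. Choose $C_{1}$ larger than these constants $C$; this choice does
not depend on $k$. By (\ref{U}), the two right-hand sides are majorized by
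$w(\Gamma)U'M=dM/dt$ and by $U'$. Integrating gives (\ref{maj}) through order $k+1$.
\epfv

By the last assertion of Theorem \ref{formal}, we may put $t=1$ and regard $m$ and
$D$ as formal power series on $\cM$. We now state the main result.

\begin{thm}\label{main}
Let $F$ be a stable unitary superconformal full field algebra and let $E\ge2$ lie
in $\delta\N$. There is $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item The series $DP$, and the series $Pm(\psi_{1},z_{1};\dots;\psi_{n},z_{n})$ for
all $n$ and all $\psi_{i}\in\cF$, converge for $\|\varphi\|<\varepsilon$. The
convergence is uniform in $\varphi$ and locally uniform in the distinct points
$z_{i}$.
\item The sums are holomorphic in $\varphi$. They satisfy symmetry and covariance,
and the eight currents remain holomorphic or antiholomorphic. They satisfy every
Ward identity (\ref{ward}) that involves only vectors in $\cF$.
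\item For $\psi_{i},\chi_{j}\in\cF$, fixed points and $s\to0^{+}$,
\begin{multline*}
Pm(\psi_{1},z_{1};\dots;\psi_{n},z_{n};s^{D}\chi_{1},z+sy_{1};\dots;s^{D}\chi_{l},z+sy_{l})\\
=Pm\big(\psi_{1},z_{1};\dots;\psi_{n},z_{n};s^{D}Pm(\chi_{1},y_{1};\dots;\chi_{l},y_{l}),z\big)
+O(s^{E+\delta/2}).
\end{multline*}
\end{enumerate}
In particular, this holds for every unitary superconformal lattice theory $F_{\Lambda}$.
\end{thm}
\pf
Choose $\varepsilon$ inside the disc of convergence of $U$ such that
$8\pi U(\varepsilon)\le\delta/2$. By homogeneity, the term of degree $k$ in $\varphi$
is bounded by $\|\varphi\|^{k}$ times the $k$-th coefficient of the majorant in
(\ref{maj}). This proves the convergence of $DP$, and of $s^{D}P$ for every $s>0$.
Any distinct points are the centers of the leaves of a diagram without necks, and
$w$ is locally bounded as the points vary. So (\ref{maj}) proves Part 1. The
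identities in Part 2 hold at each order, so they hold for the sums.

In Part 3, the difference of the two main terms is, up to factors independent of
$s$, the amplitude of a diagram with one neck centered at $z$. Its outer radius is
fixed. Its inner radius and the radii of the enclosed leaves are proportional to
$s$. For small $s$ this diagram is reduced, $g=O(s^{E+\delta})$ and
$w\le8\pi\log(1/s)+O(1)$. The bound follows from (\ref{maj}) and the choice of
$\varepsilon$. The last statement follows from Proposition \ref{lattice}.
\epfv

\begin{exam}\label{gepner}
{\rm Let $N\ge3$. Let $\Lambda_{N}$ consist of the vectors $(p,p')/\sqrt3$, where
$p,p'\in\Z^{N}$ and $p-p'\in3\Z^{N}$. If $3$ divides $N$, let $\Lambda_{N}'$ consist
of those with
$$\sum_{i}p_{i}\in3\Z,\qquad p-p'\in3\Z^{N}+\Z(1,\dots,1).$$
Both lattices are integral, and we can take $\delta=\frac16$. The vertex
superalgebra of the lattice $\sqrt3\,\Z$ is the unitary $N=2$ minimal model of
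central charge $1$. Adding the generators of $N$ copies of it, on each side, makes
$F_{\Lambda_{N}}$ and $F_{\Lambda_{N}'}$ unitary and superconformal with $c=N$. The
exponential indexed by $(p,p')$ has $h=|p|^{2}/6$ and $q=\sum p_{i}/3$.

The first theory is the Landau--Ginzburg model with potential
$x_{1}^{3}+\dots+x_{N}^{3}$. The second is the Neveu--Schwarz sector of the Gepner
model $(1)^{N}$ \cite{G}. For $N=6$ it is a point of the K3 moduli space of the
physics literature (see \cite{NW}).

The space $\cM$ has a basis of exponentials. They are those for which each of $p$
and $p'$ is, up to sign, a vector with three entries $1$ and all other entries $0$.
Counting them gives
$$\dim\cM=2\binom{N}{3}\ \mbox{ for }\Lambda_{N},\qquad
\dim\cM=80\ \mbox{ for }\Lambda_{6}',\qquad \dim\cM=168\ \mbox{ for }\Lambda_{9}'.$$
Theorem \ref{main} gives convergent correlation functions on a neighborhood of the
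origin in each of these spaces.}
\end{exam}

\begin{exam}
{\rm We show that the families in Example \ref{gepner} leave the class of lattice
theories. At $t=0$, the vector $\cO_{\varphi}$ is a linear combination of
exponentials whose $p$ is, up to sign, a permutation of $(-2,1,1,0,\dots,0)$.
Different basis vectors of $\cM$ give disjoint sets of exponentials. Let
$H:F_{1,0}\to F_{1,1}$ be the corresponding block of $-\pi\cO_{\varphi}(1)$ at
$t=0$. Since $K(1)$ has zero diagonal blocks, Lemma \ref{current} gives
$$\bar L(-1)=tH+O(t^{2})\quad\mbox{on }F_{1,0}.$$
For a holomorphic Heisenberg current $v$, we have $Hv=\pi v_{(0)}\cO_{\varphi}$.
Hence $H\ne0$ whenever $\varphi\ne0$, and every direction in $\cM$ gives a
nontrivial deformation. If all coordinates of $\varphi$ are nonzero, the vectors
$p$ that occur span the hyperplane $\sum p_{i}=0$. Then the multiples of $J$ are the
only Heisenberg currents that remain holomorphic. In contrast, a deformation by
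products of the Heisenberg currents preserves all of them.

Now let $\varphi\ne0$ be real, in the sense that $\cO_{\varphi}(1)$ is symmetric at
$t=0$. Lemma \ref{current} also gives $\bar L(1)=tH^{*}+O(t^{2})$ on $F_{1,1}$. Using
$[\bar L(1),\bar L(-1)]=2\bar L(0)$ and (\ref{dl}), we obtain
$$D=1+t^{2}H^{*}H+O(t^{3})\quad\mbox{on }F_{1,0}.$$
By Theorem \ref{main}, the trace of $D$ on $F_{1,0}$ is a nonconstant analytic
function of $t$ near $0$. So for all but countably many small real $t$, the
operator $D$ has an eigenvalue that is not rational.}
\end{exam}

\end{document}
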